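\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{subsection}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{thm}[1]{\par\medskip\noindent{\bf Theorem #1}\ \itshape}{\par\medskip}
\newcommand{\pf}{\par\noindent{\em Proof.} }
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathsf s}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bh}{\mathbf h}
\newcommand{\bg}{\mathbf g}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Whittaker model of the center and theta functions of Wilson loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
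\maketitle

\begin{abstract}
In 1999 Sevostyanov carried Kostant's Whittaker model over to quantum groups,
where it turns central elements into deformed Toda Hamiltonians. We study functions of a
similar form in the canonical bases of Fock and Goncharov. Let $G$ be a complex simple
adjoint group, $S$ a marked surface and $\gamma$ an essential simple closed
curve on $S$. We prove that the sum of the eigenvalues of the monodromy along
$\gamma$ over a Weyl group orbit of weights is a theta function of the cluster
variety of $G$--local systems on $S$. For $G=PGL_2$ this is due to Mandel and
Qin. It follows that the trace of the monodromy in any representation has
non--negative coefficients in every cluster chart. For simply laced $G$ we prove
the quantum version of these statements, and we expand the deformed Toda
Hamiltonians in quantum theta functions.
\end{abstract}

\section*{Introduction}

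In 1999 Sevostyanov \cite{S} extended the Whittaker model of Kostant \cite{K} to
quantum groups. The nilpotent subalgebra of $U_q(\g)$ has no non--singular
characters, but it acquires them once the root generators are multiplied by
suitable exponentials of Cartan elements. On these characters the central
elements become the deformed Toda Hamiltonians (see also \cite{Et}). Each
Hamiltonian begins with the Harish-Chandra image of the central element, and its
other terms have positive degree in the characters.

We identify part of a canonical basis with functions of a similar form. The moduli space of
framed $G$--local systems on a marked surface is a cluster variety
\cite{FG1,GS}. The duality conjecture of Fock and Goncharov \cite{FG1,FG3}
predicts a basis of functions on it labelled by tropical points. For $PGL_2$
they built the basis from traces of powers of monodromies. In general it is
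provided by the theta functions of \cite{GHKK}, which are defined by counting
broken lines and make no reference to monodromy. Mandel and Qin \cite{MQ} proved
that the two constructions agree for $PGL_2$. In higher rank it has been an open
problem, as far as we know, to say which theta functions belong to a loop, and
even whether the traces along a simple loop are positive in all cluster charts.
Positivity was known in the charts attached to triangulations \cite{FG1,IO}.

We solve this problem for all simple groups and all essential simple closed
curves. If $\mathrm{Mon}_\gamma$ is the monodromy along $\gamma$ and $\lambda$
is an antidominant weight, then
$$
\sum_{\mu\in W\lambda}e^{\mu}(\mathrm{Mon}_\gamma)=\vartheta_{\delta(\lambda)},
$$
where $\delta$ is an explicit linear map. For simply laced $G$ the corresponding
quantum theta functions span a copy of the representation ring.

The difficulty in higher rank is that the scattering diagrams are not known
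explicitly and almost all cluster charts have no geometric meaning, so the
arguments with arcs and skeins are not available. We get around this by finding
a chart in which the trace along $\gamma$ has the form of a Whittaker model and
the Dehn twist has the form of a Toda flow. The flow changes the degree of a
tropical point in one direction only. This forces every theta function that
occurs in the trace to have degree zero, and its coefficient can then be read
from the Harish-Chandra term.

Several ingredients are borrowed. The discrete Toda flow is the factorization
dynamics of \cite{HKKR}. Its relation to Dehn twists in type $A$ is the basis of
the work of Schrader and Shapiro \cite{SS1,SS2}, and Williams \cite{W2}
expressed the Toda Hamiltonians of type $A$ as cluster characters. Iterated Dehn
twists were used to reach the tropical point of a loop in \cite{MQ}, and the
idea of bounding an expansion in many seeds at once goes back to \cite{Q}.

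In Section \ref{one} we recall theta functions and put the Whittaker model in a
form that parallels the case of surfaces. The new results are in Section
\ref{two}. Section \ref{twist} contains a general expansion theorem. Sections
\ref{surf}--\ref{loops} apply it to Wilson loops, and Section \ref{toda} applies
it to the deformed Toda lattice.

\section{Whittaker model}\label{one}

This section fixes our conventions for cluster varieties and describes the
Whittaker model in cluster coordinates.

\subsection{Notation}

Let $\g$ be a complex simple Lie algebra of rank $r$ with adjoint group $G$,
Weyl group $W$ and longest element $w_0$. We write $\alpha_i$ for the simple
roots, $P$ and $Q$ for the weight and root lattices, and $Q_+$ for the monoid
generated by the $\alpha_i$. The invariant form is normalized by
$(\alpha_i,\alpha_i)=2d_i$, where the $d_i$ are coprime positive integers. For
$\mu=\sum\mu^i\alpha_i$ put $\hgt\mu=\sum\mu^i$. Let $x_i(t)$, $y_i(t)$ be the
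simple root subgroups and $H_i(t)$ the fundamental coweights.

An element $\varphi=\sum c_\mu e^\mu$ of $\Z[P]^W$ is regarded as a class
function. The orbit sums $m_\lambda=\sum_{\mu\in W\lambda}e^\mu$, with $\lambda$
{\em antidominant}, form a basis of $\Z[P]^W$.

\subsection{Seeds and theta functions}\label{theta}

Let $M$ be a lattice with a rational skew form $\{\,,\}$. A {\em seed} $\s$ is a
basis of $M\otimes\mathbb Q$ made of elements of $M$, called vertices. Some
vertices are mutable, and a mutable vertex $z$ has a multiplier $d_z>0$ with
$\{z,M\}\subset d_z\Z$. Let $V^+(\s)$ be the monoid generated by the mutable
vertices. We write $m_v$ for the coordinate of $m\in M$ at the vertex $v$, and
$X^m$ for the monomial with exponent $m$. The $X^v$ are the cluster Poisson
coordinates.

The mutation at $z$ replaces $z$ by $-z$ and every other vertex $v$ by $T_z(v)$,
where
$$
T_z(m)=m+\max(0,\{z,m\}/d_z)\,z .
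$$
A function given by $F$ in the old seed is given by $\theta_zF$ in the new one,
where
$$
\theta_z(X^m)=X^m(1+X^z)^{\{z,m\}/d_z}.
$$
A mutation can be {\em undone}, by means of $T_z^{-1}$ and $\theta_z^{-1}$. Up
to an isomorphism of seeds this is the mutation at $-z$. A function is {\em
universally Laurent} if it is a Laurent polynomial in all seeds obtained by
mutations.

Passing to principal coefficients, we embed $M$ in a lattice $\widetilde M$ on
which the linear forms $\{z,\cdot\}$, $z$ mutable, are independent. We use the
following results of \cite{GHKK} (see Theorems 1.12, 1.13, 1.24, 6.8 and
Propositions 3.6, 6.4 there).

\medskip\noindent
($\Theta$1) A seed has a consistent scattering diagram in
$\widetilde M_{\mathbb R}$. Each wall is a cone of codimension one in a
hyperplane $\{v,\cdot\}=0$, where $v\in V^+(\s)$ is called its exponent.
Crossing the wall multiplies $X^m$ by a power series in $X^v$ with constant term
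$1$, and fixes $X^m$ if $\{v,m\}=0$. Up to a given order only finitely many
walls matter. We take all wall functions positive, so that walls do not cancel.
For a Laurent polynomial $F$ and a generic point $x$, let $F_x$ be the series
obtained by carrying $F$ to $x$ from the positive chamber, where all
$\{z,\cdot\}$ are positive. It does not depend on the path.

\medskip\noindent
($\Theta$2) For $m\in M$ there is a theta function
$\vartheta_m=X^m(1+\ldots)$, where the dots denote a series with exponents in
$V^+(\s)\setminus0$ and non--negative integer coefficients. A Laurent polynomial
$F$ has a unique, possibly infinite, expansion
$$
F=\sum a_m\vartheta_m,\qquad m\in\supp F+V^+(\s).
$$
The number $a_m$ is the coefficient of $X^m$ in $F_x$ for any generic $x$ close
enough to $m$.

\medskip\noindent
($\Theta$3) Outside the hyperplane $\{z,\cdot\}=0$, the map $T_z$ takes the
walls of a seed to the walls of the mutated seed, and acts on their exponents by
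its local linear part. The function $\vartheta_m$ becomes $\vartheta_{T_zm}$. If
$F$ is universally Laurent, the coefficient of $\vartheta_{T_zm}$ in
$\theta_zF$ is $a_m$.

\medskip
The quantum torus has the product $X^mX^{m'}=q^{\{m,m'\}}X^{m+m'}$. Put
$q_i=q^{d_i}$ and
$$
\Psi_i(X)=\prod_{n\ge0}(1+q_i^{2n+1}X)^{-1},
$$
viewed as a power series in $X$. If $d_z=d_i$, conjugation by $\Psi_i(X^z)$ is
the quantum version of $\theta_z$. The next result is due to Davison and Mandel
\cite{DM}.

\medskip\noindent
($\Theta$4) Suppose that all multipliers equal $1$. Then there are quantum theta
functions $\vartheta^q_m$, which specialize to $\vartheta_m$ at $q=1$ and
transform under quantum mutations as in ($\Theta$3). Their coefficients and
their structure constants are Laurent polynomials in a root of $q$ with
non--negative integer coefficients. The coefficients of $\vartheta^q_m$ are
invariant under $q\mapsto q^{-1}$.

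\subsection{The Whittaker model and the Toda flow}\label{whit}

Let $\bi=(i_1,\ldots,i_a)$ and $\bj=(j_1,\ldots,j_b)$ be words, each containing
all the indices $1,\ldots,r$. Introduce independent vectors $t_k$, $s_l$ and a
copy $\delta(P)$ of $P$. Their only nonzero brackets are
\begin{equation}\label{br}
\begin{array}{ll}
\{t_k,t_{k'}\}=\frac12(\alpha_{i_k},\alpha_{i_{k'}}),\ k<k',&
\{t_k,\delta(\mu)\}=\frac12(\mu,\alpha_{i_k}),\\[2mm]
\{s_l,s_{l'}\}=-\frac12(\alpha_{j_l},\alpha_{j_{l'}}),\ l<l',&
\{s_l,\delta(\mu)\}=\frac12(\mu,\alpha_{j_l}).
\end{array}
\end{equation}
The sums $\sum_{i_k=i}X^{t_k}$ satisfy the quantum Serre relations. This is
Feigin's homomorphism \cite{B}. If $\bi$ is a Coxeter word, each sum is one
monomial, and these monomials can be made to commute by adding elements of
$\delta(P\otimes\mathbb Q)$ to their exponents. The linear equations for these
elements are the ones by which non--singular characters are found in \cite{S}.
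So the two words play the role of a pair of non--singular characters.

Mark the letters of $\bj$ with bars. Attach the vector $t_k$ to the letter $i_k$
and $-s_l$ to the letter $\bar j_l$. A shuffle of $\bar\bj$ and $\bi$ defines a
seed whose vertices lie on $r$ {\em levels} \cite{FG2}. On level $i$, between two
consecutive letters with index $i$, there is a vertex equal to the vector of the
right letter minus that of the left one. One more vertex closes the level into a
cycle. It equals $\delta(\alpha_i)$ plus the first vector of the level minus the
last. All these vertices are mutable, with multiplier $d_i$. Let $M$ be spanned
by the vertices and $\delta(P)$. Define $\deg:M\to Q$ and $L:M\to M$ by
\begin{equation}\label{deg}
\{m,\delta(\mu)\}=(\mu,\deg m),\qquad L(m)=m+\delta(\deg m).
\end{equation}

Adjacent letters $\bar j_l,i_k$ with different indices can be interchanged
without changing the seed. If $j_l=i_k=i$, then $z=s_l+t_k$ is a vertex of
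degree $\alpha_i$. By (\ref{br}), the mutation at $z$ adds $z$ to its two
neighbours on level $i$ and changes no other vertex. So it interchanges the two
letters. We call the sequence of mutations that leads from $(\bar\bj,\bi)$ to
$(\bi,\bar\bj)$ the {\em Toda flow}. Comparing vertices, we see that it takes the
seed $\s$ of $(\bar\bj,\bi)$ to $L\s$.

Let $V$ be a finite--dimensional module of type $1$ over $U_q(\g)$, with the
usual generators $E_i,F_i,K_i$. Let $\bh$ act on the weight space $V_\mu$ by
$X^{\delta(\mu)/2}$. For $i=i_k$ and $j=j_l$ put
$$
\bx_k=\Psi_i\bigl(-(q_i-q_i^{-1})X^{t_k}E_i\bigr)^{-1},\qquad
\by_l=\Psi_j\bigl((q_j-q_j^{-1})X^{s_l}F_j\bigr).
$$
These are $q$--exponentials, equal at $q=1$ to $x_i(X^{t_k})$ and
$y_j(X^{s_l})$. Define
\begin{equation}\label{W}
\cW_V=\tr_V\bigl(\bh\,\by_1\cdots\by_b\,\bx_1\cdots\bx_a\,\bh\bigr).
\end{equation}
This is the formula of \cite{S} for the image of the Casimir element $C_V$ in
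the Whittaker model, rewritten for two arbitrary words. For
$\varphi=\sum c_\mu e^\mu$ we write $\varphi(X^\delta)=\sum c_\mu
X^{\delta(\mu)}$. A term has {\em positive degree} if the degree of its exponent
lies in $Q_+\setminus0$.

\begin{thm}{A}
The element $\cW_V$ equals $(\operatorname{ch}V)(X^\delta)$ plus terms of
positive degree. The quantum Toda flow takes $\cW_V$ to $L\cW_V$.
\end{thm}

\pf Write $\by=\by_1\cdots\by_b$ and $\bx=\bx_1\cdots\bx_a$, and decompose them
into blocks between weight spaces. The trace of $\by_{\mu\nu}\bx_{\nu\mu}$ is
homogeneous of degree $\nu-\mu\in Q_+$, and it equals $\dim V_\mu$ if $\nu=\mu$.
This gives the first statement.

Let $\bg$ be the product of the $\by_l$ and $\bx_k$ in the order of a shuffle in
which $\bar j_l$ immediately precedes $i_k$. If $j_l\neq i_k$, the two factors
commute. Suppose $j_l=i_k=i$. Put $z=s_l+t_k$ and $k^\pm=X^zK_i^{\pm1}$, and
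write $\bx_k=\Psi_i(e)^{-1}$, $\by_l=\Psi_i(f)$. Then
$$
[e,f]=(q_i-q_i^{-1})(k^--k^+),\quad k^\pm e=q_i^{\pm2}ek^\pm,\quad
k^\pm f=q_i^{\mp2}fk^\pm .
$$
Computing $[e^n,f]$ gives $\Psi_i(e)(f+k^+)=(f+k^-)\Psi_i(e)$. Recall that
$\Psi_i(A+B)=\Psi_i(B)\Psi_i(A)$ if $AB=q_i^2BA$. Hence
$\Psi_i(e)\Psi_i(k^+)\Psi_i(f)=\Psi_i(f)\Psi_i(k^-)\Psi_i(e)$, that is,
$$
\Psi_i(k^+)\,\by_l\bx_k=\bx_k\by_l\,\Psi_i(k^-).
$$
By (\ref{br}), $k^+$ commutes with the factors of $\bg$ to the left of this
pair, and $k^-$ with those to its right. Also $X^z\bh=\bh k^+$ and
$\bh X^z=k^-\bh$. So conjugation by $\Psi_i(X^z)$ interchanges the two factors
in $\bh\bg\bh$.

Thus the flow takes $\cW_V$ to $\tr_V(\bh\bx\by\bh)$. The entries of $\bx$
commute with those of $\by$. A monomial $X^m$ of
$\tr\by_{\mu\nu}\bx_{\nu\mu}$ contributes $X^{m+\delta(\mu)}$ to the first trace
and $X^{m+\delta(\nu)}$ to the second. As $\deg m=\nu-\mu$, these exponents are
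related by $L$. The theorem is proved.

\section{Theta functions of Wilson loops}\label{two}

We first show that the two properties in Theorem A determine the theta
expansion of a function. Then we establish the same properties for the traces
along a simple closed curve.

\subsection{Twisting sequences}\label{twist}

Here we isolate what is needed from the Toda flow. Let $\s_0$ be a seed in $M$.
Let $\delta:P\to M$ be an additive map with isotropic image, such that
(\ref{deg}) defines a map $\deg:M\to Q$, and let $L$ be given by (\ref{deg}).

\begin{definition}\label{deftw}\rm
A {\em twisting sequence} consists of seeds $\s_n$, $n\in\Z$, an integer
$\ell\geq1$ and a real linear form $p$ on $M$ with the following properties.

(T1) The step from $\s_n$ to $\s_{n+1}$ has three stages. The first is a
sequence, possibly empty, of mutations at vertices of degree $0$. The second is
a sequence of mutations at vertices whose degrees are simple roots, and every
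simple root occurs. The third undoes the mutations of the first, in reverse
order.

(T2) $\s_{n+\ell}=L\s_n$.

(T3) The form $p$ is non--negative on $V^+(\s_0)$, and
$p\circ\delta=\ell\cdot\hgt$. The form $p_n=p-n\cdot\hgt\circ\deg$ equals $0$ on
the vertices mutated in the first stage of step $n$, and $\frac12$ on those
mutated in the second.

A function given by $F$ in $\s_0$ is {\em invariant} if it is given by $L^kF$ in
$\s_{k\ell}$ for all $k\in\Z$.
\end{definition}

Note that $L^k(m)=m+k\delta(\deg m)$ and $p_{k\ell}\circ L^k=p$. The map
$\delta$ is injective, because all simple roots occur as degrees. Hence for any
finite set $\Sigma\subset M$,
\begin{equation}\label{line}
L^km\in\Sigma+V^+(\s_0)\ \mbox{ for all }k\in\Z\quad\Longrightarrow\quad
\deg m=0 .
\end{equation}
Indeed, the coordinates of $m+k\delta(\deg m)$ are bounded below, so
$\delta(\deg m)=0$.

\begin{thm}{B}
Let $F$ be an invariant universally Laurent function. Suppose that
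$F=\sum_\mu c_\mu X^{\delta(\mu)}$ plus terms of positive degree. Then
$$
F=\sum_{\lambda\ \mathrm{antidominant}}c_\lambda\,\vartheta_{\delta(\lambda)} .
$$
\end{thm}

The proof rests on two lemmas. The maps $T_z^{\pm1}$ carry a point of
$\widetilde M_{\mathbb R}$ from $\s_0$ to all the seeds of the sequence. Call the
point {\em stable} if it meets every second--stage mutation, at a vertex $z$,
with $\{z,\cdot\}\le0$. Then the second stages do not move it and the third
stages cancel the first, so its image in every $\s_n$ is the point itself.

\begin{lemma}\label{stable}
If $\vartheta_m$ occurs in an invariant universally Laurent function $F$, then
$m$ is stable and $\deg m=0$.
\end{lemma}

\pf Let $m_n$ be the image of $m$ in $\s_n$, and put $D_n=\hgt\deg m_n$. Step $n$
adds to $m_n$ multiples of the first--stage vertices and non--negative multiples
of the second--stage vertices. Let $C_n\ge0$ be the sum of the latter multiples.
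By (T1) and (T3),
$$
D_{n+1}=D_n+C_n,\qquad p_n(m_{n+1})=p_n(m_n)+\tfrac12C_n .
$$
Therefore
\begin{equation}\label{conc}
p_{n+1}(m_{n+1})-p_n(m_n)=\tfrac12C_n-D_{n+1}=-\tfrac12(D_n+D_{n+1}).
\end{equation}
As $D_n$ does not decrease, $p_n(m_n)$ is a concave function of $n\in\Z$.

By ($\Theta$3), $\vartheta_{m_n}$ occurs in the expansion of $F$ in $\s_n$. So
invariance and ($\Theta$2) give
\begin{equation}\label{cone}
m_{k\ell}\in L^k\bigl(\supp F+V^+(\s_0)\bigr).
\end{equation}
Thus $p_{k\ell}(m_{k\ell})$ is at least the minimum of $p$ on $\supp F$. A
concave function on $\Z$ that is bounded below on $\ell\Z$ is constant. By
(\ref{conc}), $D_n+D_{n+1}=0$ for all $n$, and so all $D_n$ and $C_n$ vanish.
This means that $m$ is stable. Now $m_{k\ell}=m$, and (\ref{cone}) and
(\ref{line}) give $\deg m=0$.

\begin{lemma}\label{walls}
Let $m$ be stable, let $\nu$ be a regular dominant real weight and let $t>0$.
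Then every wall of $\s_0$ through $x=m-t\delta(\nu)$ has an exponent of degree
$0$.
\end{lemma}

\pf We have $\{z,x\}=\{z,m\}-t(\nu,\deg z)$, and all the maps $T_z$ of degree
$0$ commute with translation by $\delta(\nu)$. So $x$ is stable, and it meets the
second--stage mutations with strictly negative brackets. For any finite set of
steps, the same holds for all points near $x$.

Suppose that a wall through $x$ has exponent $v$ with $\deg v\ne0$. Take a
generic point of it near $x$, and carry the wall along these steps by
($\Theta$3). A mutation at a vertex $z$ of degree $0$ preserves the degree of
the exponent. The exponent is therefore not proportional to $z$, and the wall is
not contained in $\{z,\cdot\}=0$. The second--stage mutations are the identity
near our point, and the third stage cancels the first. Hence $v$ is the exponent
of a wall in every $\s_n$. In particular $v\in V^+(\s_{k\ell})=L^kV^+(\s_0)$ for
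all $k$, which contradicts (\ref{line}).

\medskip\noindent
{\em Proof of Theorem B.} Let $m\in M$ be stable with $\deg m=0$. We compute the
coefficient $a_m$ of $\vartheta_m$ in $F$. Only finitely many walls affect the
coefficient of $X^m$ in the series $F_x$, and we discard the others. Fix a
regular dominant $\nu$ with $(\nu,\beta)\ne0$ for all nonzero $\beta\in Q$, and a
generic point $x_0$ of the positive chamber. Take a small $\epsilon>0$, then a
large $R$, and then a generic $x$ very close to $m-\epsilon\delta(\nu)$. Join
$x_0$ to $x$ by the three segments
$$
x_0\ \longrightarrow\ x_0-R\delta(\nu)\ \longrightarrow\ x-R\delta(\nu)\
\longrightarrow\ x .
$$
Let $v$ be the exponent of a wall that is crossed. On the first segment
$(\nu,\deg v)>0$, because $\{v,x_0\}>0$. On the second segment $(\nu,\deg v)=0$,
because $R$ is large, and so $\deg v=0$. On the third segment $\deg v=0$ by
Lemma \ref{walls}.

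Grade the monomials by $(\nu,\deg)$. A wall with $(\nu,\deg v)>0$ acts as the
identity modulo terms of higher grade. A wall with $\deg v=0$ preserves the
grading and fixes every $X^{\delta(\mu)}$. So $F_x$ equals
$\sum c_\mu X^{\delta(\mu)}$ plus terms of positive grade. By ($\Theta$2),
$a_m=c_\mu$ if $m=\delta(\mu)$, and $a_m=0$ if $m\notin\delta(P)$.

By Lemma \ref{stable} all other coefficients $a_m$ vanish. It remains to decide
when $\delta(\mu)$ is stable. Mutations of degree $0$ fix this point, and
$\{z,\delta(\mu)\}=(\mu,\alpha_i)$ if $\deg z=\alpha_i$. So it is stable exactly
when $\mu$ is antidominant. The proof is complete.

\subsection{Local systems on surfaces}\label{surf}

We recall the cluster structure of Goncharov and Shen \cite{GS}. The description
of monodromies can also be found in \cite{IO}, and for $PGL_n$ in \cite{FG1}.

Let $S$ be a connected compact oriented surface with a finite non--empty set of
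marked points. These are punctures and boundary points, with at least one point
on each boundary component. Let $\mathcal P_{G,S}$ be the moduli space of framed
$G$--local systems with pinnings. We use ideal triangulations of $S$ without
self--folded triangles. A triangle is {\em decorated} by choosing a corner and a
reduced word for $w_0$.

A decorated triangulation gives a seed for $\mathcal P_{G,S}$, compatibly with
the action of the mapping class group. It has $r$ vertices on each edge and
$l(w_0)-r$ vertices inside each triangle. Only the vertices on boundary edges
are frozen. The seed is amalgamated from those of the triangles: a vector is
given by its coordinates on each triangle, which agree on common edges, and the
bracket is the sum of the brackets of the triangles. With a suitable orientation
of $S$ the following holds.

\medskip\noindent
(S1) Let a path cross a triangle around the chosen corner $c$. It reads a reduced
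word for $w_0$, which is unbarred if $c$ is on its left and barred if $c$ is on
its right. The vertices inside the triangle and on the two sides crossed lie on
$r$ levels. Those of level $i$ correspond to the intervals into which the
letters with index $i$ cut the word. The parallel transport is the ordered
product of $x_i(1)$ for the letters $i$, $y_i(1)$ for the letters $\bar i$, and
$H_i(X^v)$ for the vertices $v$ of level $i$. The vertices of an edge are counted
once at each crossing of that edge.

\medskip\noindent
(S2) Let $\kappa_c(\mu)$ be the vector on this triangle with coordinates $\mu^i$
on level $i$ and $0$ on the third side. In the triangle,
$\{v,\kappa_c(\mu)\}=0$ if $v$ is inside or on the third side. For a vertex $v$
of level $i$ the bracket is $\frac12(\mu,\alpha_i)$ at the start of an unbarred
word or the end of a barred one. It is $-\frac12(\mu,\alpha_i)$ at the end of an
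unbarred word or the start of a barred one.

\medskip\noindent
(S3) A change of decoration of a triangle is a sequence of mutations at the
vertices inside it. These mutations fix $\kappa_c(\mu)$, so this vector is
defined for every corner and every decoration.

\medskip\noindent
(S4) Let a path cross two adjacent triangles and read the word $(\bar\bj,\bi)$.
The flip of their common edge is the sequence of mutations that turns this word
into $(\bi,\bar\bj)$. As in Section \ref{whit}, each mutation adds the mutated
vertex to its two neighbours on the same level and changes no other vertex.

\medskip\noindent
(S5) Regular functions on $\mathcal P_{G,S}$ are universally Laurent (see also
\cite{Sh}).

\subsection{The Whittaker model attached to a curve}\label{curve}

Let $\gamma$ be a simple closed curve on $S$. We assume that it is {\em
essential}, that is, neither contractible nor homotopic to a puncture. It may be
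parallel to a boundary component, and it may cut off a subsurface without marked
points. Orient $\gamma$ so that there is a marked point on its left. Reversing
the orientation only replaces $e^\mu$ by $e^{-\mu}$ in the class functions.

Push $\gamma$ to the left along an arc, to a loop $e_0$ based at that marked
point. Remove the annulus between $e_0$ and $\gamma$, and contract the boundary
circle $\gamma$ to a new puncture $o$. If $e_0$ cuts off an unpunctured bigon,
discard it. We call the situation {\em exceptional} if $e_0$ bounds a monogon
with one puncture different from $o$, and then we set this monogon aside. Choose
a decorated triangulation $\Delta_o$ of what remains. We can and do require that
it has no self--folded triangles, except possibly one enclosing $o$ (see
\cite{FST}, Lemma 2.13). Let $\ell$ be the number of ends of edges at $o$.

Each such end gives a triangulation of $S$. Slit the surface along the edge, and
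insert a triangle $\Pi$ with base $e_0$ and with apex at the far end of the edge.
Its other sides $e_-$, $e_+$ are the two copies of the slit edge. In the
exceptional case, glue the monogon back to $\Pi$. The result is a punctured bigon
with sides $e_\pm$. We denote it again by $\Pi$, and cut it into two triangles by
the arcs from its puncture to its two corners. In both cases $\Pi$ is decorated
at the apex, and no triangle is self--folded.

The curve $\gamma$ crosses $\Pi$ from $e_-$ to $e_+$ with the apex on its right.
There it reads a barred word $\bar\bj$, which is a reduced word for $w_0$ or a
concatenation of two such words. It then passes the $\ell$ corners of $\Delta_o$
at $o$, keeping each on its left. If both ends of the slit edge are at $o$, it
also crosses $\Pi$ a second time, from $e_+$ to $e_-$, with the apex on its left.

Fix one end, and let $\s_0$ be the seed of this triangulation. Define
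$\delta(\mu)$ on each triangle as the sum of the $\kappa_c(\mu)$ over all
passages of $\gamma$ through it. Let $M$ be spanned by the vertices and
$\delta(P)$. For an edge $e$ crossed by $\gamma$ put $m(e)=\sum m_v\alpha_i$,
where $v$ is the vertex of level $i$ on $e$. For $e_\pm$ the levels are those of
the first crossing of $\Pi$. By (S2), the contributions to $\{v,\delta(\mu)\}$
cancel at each crossing of an edge, except where $\gamma$ enters and leaves the
barred word. Hence
\begin{equation}\label{degs}
\deg m=m(e_+)-m(e_-).
\end{equation}
In particular $\deg\delta(\mu)=0$, so $\delta(P)$ is isotropic.

\begin{lemma}\label{seq}
The seed $\s_0$ belongs to a twisting sequence in which $\s_\ell$ is the seed of
the triangulation obtained by a Dehn twist along $\gamma$.
\end{lemma}

\pf Let $\nabla$ be the triangle that $\gamma$ enters after its first crossing of
$\Pi$. Let $c$ be the corner it passes there and $e$ the side through which it
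leaves. We define a step as follows. First, change the decoration of $\nabla$ so
that $c$ is chosen and $\gamma$ reads a word $\bi$. Second, move $\bar\bj$ past
$\bi$ by (S4). This takes one flip, or two in the exceptional case, and it moves
$\Pi$ to the next end at $o$. The vertices inside $\nabla$ are the same vectors
after this stage as before it, namely the differences $t_{k'}-t_k$ of Section
\ref{whit}. So, third, we can restore the decoration of $\nabla$ by undoing the
first stage. Repeating the step in both directions gives seeds $\s_n$, $n\in\Z$.
After $\ell$ steps $\Pi$ has gone once around $o$, which is a Dehn twist.

Fix $m\in M$ and follow its coordinates in one step. Define the {\em jump} at a
letter as the coordinate on its right minus the coordinate on its left, on the
level of that letter. A mutation at $z$ in the second stage replaces $m_z$ by the
sum of the two neighbouring coordinates minus $m_z$, and keeps all other
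coordinates. So it preserves the jump at every letter. The right side of
(\ref{degs}) is the total jump of the barred word, and therefore (\ref{degs})
holds in every $\s_n$.

The first--stage vertices lie inside $\nabla$ and have degree $0$. A
second--stage vertex is the sum of the vertices of some level $i$ that lie
between a letter of $\bar\bj$ and a letter of $\bi$. Exactly one of these is on
$e_+$, and the others are inside $\Pi$ or $\nabla$. So its degree is $\alpha_i$.
This proves (T1).

After the step, the word $\bi$ starts from the coordinates $m(e_-)$ in place of
$m(e_+)$, with the same jumps. So the coordinates of $m$ on the triangle $\nabla$
of $\Delta_o$ change by $-\kappa_c(\deg m)$. By (S3) this is also true in the
original decoration of $\nabla$. The coordinates on the other triangles of
$\Delta_o$ do not change. Summing over the $\ell$ corners, we find that the
coordinates of $m$ in $\s_\ell$ and those of $m-\delta(\deg m)$ in $\s_0$ agree
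on all triangles of $\Delta_o$. They also agree on $\Pi$. Indeed, they agree on
$e_-$, the jumps in $\Pi$ have not changed, and $\delta$ is constant along each
level of $\Pi$. At the vertices of $\Pi$ outside the levels, $\delta$ vanishes
and the coordinates never change. Thus $\s_\ell=L\s_0$. The same computation
applies from any $\s_n$, and (T2) follows.

Let $p_n(m)$ be the sum of the coordinates of $m$ in $\s_n$ over the vertices on
the edges of $\Delta_o$. Here the slit edge contributes the average of the sums
on $e_+$ and $e_-$. Put $D=\hgt\deg m$. In one step the contribution of the slit
edge drops from this average to the sum on $e_-$, that is, by $D/2$. The edge $e$
is slit, with coordinates $m(e)$ and $m(e)-\deg m$ on its two copies, so its
contribution also drops by $D/2$. If $\ell=1$ these two changes happen to the
same edge. In all cases $p_{n+1}=p_n-\hgt\circ\deg$. By (T2) we have
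$p_\ell\circ L=p_0$, which gives $p_0\circ\delta=\ell\cdot\hgt$. The rest of (T3)
follows from the description of the mutated vertices above. The lemma is proved.

\medskip
For $\varphi\in\Z[P]^W$ let $\cW_\gamma(\varphi)$ be the value of $\varphi$ on the
monodromy along $\gamma$. If $\varphi$ involves weights outside $Q$, we evaluate
the product in (S1) in the simply connected group, using positive roots of the
cluster coordinates. The next theorem is the counterpart of Theorem A.

\begin{thm}{$\mathbf A_\gamma$}
The function $\cW_\gamma(\varphi)$ is universally Laurent and invariant. In the
seed $\s_0$ it equals $\varphi(X^\delta)$ plus terms of positive degree.
\end{thm}

\pf We may assume that $\varphi$ is supported on one coset $\mu+Q$. Then
$\cW_\gamma(\varphi)$ is $X^{\delta(\mu)}$ times a rational function of the
cluster coordinates, and this form is preserved by mutations. A power of it is a
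regular function on $\mathcal P_{G,S}$, hence universally Laurent by (S5). Since
the Laurent polynomial ring of $M$ is integrally closed, $\cW_\gamma(\varphi)$ is
universally Laurent too. The Dehn twist along $\gamma$ preserves the conjugacy
class of the monodromy along $\gamma$. So the function is invariant by Lemma
\ref{seq}.

Rescale $X^m$ by $\prod_i\epsilon_i^{(\deg m)^i}$. By (\ref{degs}) this
multiplies the coordinate of level $i$ on $e_\pm$ by $\epsilon_i^{\pm1}$ and fixes
the others. The rescaling commutes with changes of decoration. Count the factors
of $e_\pm$ as part of the transport through $\Pi$. Then the transports through
the other triangles are unchanged, and they are upper triangular by (S1). Each
transport through $\Pi$ is conjugated by an element of the torus. At the first
crossing this replaces $y_i(t)$ by $y_i(\epsilon_it)$. At the second crossing, if
there is one, it multiplies the argument of each $x_j(t)$ by one of the
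$\epsilon_i$.

So the rescaled monodromy is polynomial in the $\epsilon_i$. At $\epsilon=0$ it is
upper triangular, and its diagonal part takes the value $X^{\delta(\mu)}$ on the
weight $\mu$. This proves the last statement.

\subsection{Wilson loops}\label{loops}

Our main result now follows from Theorem B, Lemma \ref{seq} and Theorem
$\mathrm A_\gamma$.

\begin{thm}{$\mathbf B_\gamma$}
Let $G$ be a complex simple adjoint group and $\gamma$ an essential simple closed
curve on a marked surface $S$. For every antidominant weight $\lambda$,
$$
\cW_\gamma(m_\lambda)=\vartheta_{\delta(\lambda)} .
$$
\end{thm}

A character is a non--negative combination of orbit sums. So ($\Theta$2) and
($\Theta$3) give the following.

\begin{corollary}
The trace of the monodromy along $\gamma$ in a finite--dimensional representation
$V$ equals $\sum_\lambda\dim V_\lambda\,\vartheta_{\delta(\lambda)}$, summed over
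antidominant $\lambda$. In every cluster chart of $\mathcal P_{G,S}$ it is a
Laurent polynomial with non--negative integer coefficients.
\end{corollary}

\begin{thm}{$\mathbf C_\gamma$}
Let $G$ be simply laced, and define a linear map $\cW^q_\gamma$ on $\Z[P]^W$ by
$\cW^q_\gamma(m_\lambda)=\vartheta^q_{\delta(\lambda)}$. In the seed $\s_0$ the
element $\cW_\gamma^q(\varphi)$ equals $\varphi(X^\delta)$ plus terms of positive
degree. The map $\cW_\gamma^q$ is an injective ring homomorphism and specializes
to $\cW_\gamma$ at $q=1$. It takes the character of any representation to an
element that is a Laurent polynomial with positive coefficients in every quantum
cluster chart.
\end{thm}

\pf By ($\Theta$4) nothing cancels at $q=1$. So $\vartheta^q_{\delta(\lambda)}$
has the same exponents as $\cW_\gamma(m_\lambda)$ in every chart. This gives the
last statement. The coefficient of $X^{\delta(\mu)}$, $\mu\in W\lambda$, is
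positive and equals $1$ at $q=1$, so it is a power of $q$. It is invariant under
$q\mapsto q^{-1}$, so it equals $1$. This gives the first statement, and
injectivity follows.

The structure constants are positive as well. By Theorem $\mathrm B_\gamma$, the
product $\vartheta^q_{\delta(\lambda)}\vartheta^q_{\delta(\lambda')}$ is therefore
a finite combination of the $\vartheta^q_{\delta(\nu)}$ with $\nu$ antidominant.
Compare the terms of degree $0$. Since $\delta(P)$ is isotropic, the coefficients
are those of $m_\lambda m_{\lambda'}$ in the basis $m_\nu$. The theorem is proved.

\begin{remark}\rm
The restriction to simply laced groups in Theorem $\mathrm C_\gamma$ comes from
($\Theta$4), and we make no claim about quantum theta functions in the other
types. We also do not treat products of Wilson loops along several non--isotopic
curves.
\end{remark}

\subsection{Deformed Toda Hamiltonians}\label{toda}

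We return to the seed of Section \ref{whit}, and assume that $\bi$ and $\bj$ are
reduced words. For Coxeter words the elements $\cW_V$ are the deformed Toda
Hamiltonians.

\begin{thm}{D}
At $q=1$ we have $\cW_V=\sum_\lambda\dim V_\lambda\,\vartheta_{\delta(\lambda)}$,
summed over antidominant $\lambda$. If $\g$ is simply laced, then
$$
\cW_V=\sum_\lambda\dim V_\lambda\,\vartheta^q_{\delta(\lambda)}
$$
holds in the quantum torus.
\end{thm}

\pf The iterates of the Toda flow form a twisting sequence with $\ell=1$ and
empty first stages. For $p$ we take half the sum of the coordinates at the $2r$
vertices of nonzero degree.

At $q=1$ the function $\cW_V$ is the character of $V$ restricted to a double
Bruhat cell, and such a restriction is regular on the cluster variety of the cell
\cite{FG2,W1}. Every vertex of our seed is mutable for one of the two double
words $(\bar\bj,\bi)$ and $(\bi,\bar\bj)$. So $\cW_V$ remains Laurent after any
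single mutation, and it is universally Laurent by \cite{GHK}, Theorem 3.9. The
first statement follows from Theorems A and B.

Let $\g$ be simply laced, and let $F$ be the difference of the two sides of the
quantum identity. As in the proof of Theorem $\mathrm C_\gamma$, $F$ is a Laurent
polynomial and all its terms have positive degree. The point $\delta(\lambda)$ is
stable and fixed by $L$. So by ($\Theta$4) and Theorem A, the quantum Toda flow
takes $F$ to $LF$. The flow consists of conjugations by series in monomials of
positive degree. Hence it does not change the part of $F$ on which $\hgt\deg$ is
smallest, and that part is fixed by $L$. But $L$ has no finite orbits on
exponents of nonzero degree. Thus $F=0$.

\medskip
The same proof applies on a surface whenever $\ell=1$ and $\Pi$ is a triangle.
Then the vertices crossed by $\gamma$ form the seed of Section \ref{whit} for two
reduced words of $w_0$, and $\cW^q_\gamma(\operatorname{ch}V)$ is given by the
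Whittaker formula (\ref{W}).

For example, let $\g=\mathfrak{sl}(n)$ and $\bi=\bj=(1,\ldots,n-1)$. Let $V$ be
the vector representation, with weights $\varepsilon_1,\ldots,\varepsilon_n$.
Formula (\ref{W}) and Theorem D give
$$
\vartheta^q_{\delta(\varepsilon_n)}=\sum_{j=1}^nX^{\delta(\varepsilon_j)}
+\sum_{i=1}^{n-1}X^{\delta(\varepsilon_{i+1})+s_i+t_i}.
$$
After a monomial change of variables this is the first deformed Toda Hamiltonian
of \cite{Et,S}. For the adjoint representation, $\cW_V$ is the theta function of
the lowest root plus the constant $n-1$.

\begin{thebibliography}{GHKK}

\bibitem[B]{B} A. Berenstein, Group-like elements in quantum groups and Feigin's
conjecture, arXiv:q-alg/9605016.

\bibitem[DM]{DM} B. Davison, T. Mandel, Strong positivity for quantum theta bases
of quantum cluster algebras, Invent. Math. 226 (2021).

\bibitem[Et]{Et} P. Etingof, Whittaker functions on quantum groups and
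$q$-deformed Toda operators, arXiv:math/9901053.

\bibitem[FG1]{FG1} V. Fock, A. Goncharov, Moduli spaces of local systems and
higher Teichm\"uller theory, Publ. Math. IH\'ES 103 (2006).

\bibitem[FG2]{FG2} V. Fock, A. Goncharov, Cluster $\mathcal X$-varieties,
amalgamation, and Poisson--Lie groups, Progr. Math. 253 (2006).

\bibitem[FG3]{FG3} V. Fock, A. Goncharov, Cluster ensembles, quantization and the
dilogarithm, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[FST]{FST} S. Fomin, M. Shapiro, D. Thurston, Cluster algebras and
triangulated surfaces. Part I: Cluster complexes, Acta Math. 201 (2008).

\bibitem[GS]{GS} A. Goncharov, L. Shen, Quantum geometry of moduli spaces of
local systems and representation theory, arXiv:1904.10491.

\bibitem[GHK]{GHK} M. Gross, P. Hacking, S. Keel, Birational geometry of cluster
algebras, Algebr. Geom. 2 (2015).

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, Canonical
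bases for cluster algebras, J. Amer. Math. Soc. 31 (2018).

\bibitem[HKKR]{HKKR} T. Hoffmann, J. Kellendonk, N. Kutz, N. Reshetikhin,
Factorization dynamics and Coxeter--Toda lattices, Comm. Math. Phys. 212 (2000).

\bibitem[IO]{IO} T. Ishibashi, H. Oya, Wilson lines and their Laurent positivity,
Math. Z. 305 (2023).

\bibitem[K]{K} B. Kostant, On Whittaker vectors and representation theory,
Invent. Math. 48 (1978).

\bibitem[MQ]{MQ} T. Mandel, F. Qin, Bracelets bases are theta bases,
arXiv:2301.11101.

\bibitem[Q]{Q} F. Qin, Bases for upper cluster algebras and tropical points,
J. Eur. Math. Soc. 26 (2024).

\bibitem[SS1]{SS1} G. Schrader, A. Shapiro, Continuous tensor categories from
quantum groups I: algebraic aspects, arXiv:1708.08107.

\bibitem[SS2]{SS2} G. Schrader, A. Shapiro, The algebraic modular functor
conjecture in type $A_n$ quantum Teichm\"uller theory, arXiv:2509.03820.

\bibitem[S]{S} A. Sevostyanov, Quantum deformation of Whittaker modules and the
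Toda lattice, Duke Math. J. 105 (2000).

\bibitem[Sh]{Sh} L. Shen, Duals of semisimple Poisson--Lie groups and cluster
theory of moduli spaces of $G$-local systems, Int. Math. Res. Not. (2022).

\bibitem[W1]{W1} H. Williams, Cluster ensembles and Kac--Moody groups, Adv. Math.
247 (2013).

\bibitem[W2]{W2} H. Williams, Toda systems, cluster characters, and spectral
networks, Comm. Math. Phys. 348 (2016).

\end{thebibliography}

\end{document}
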